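\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{setup}[defn]{Setup}
\newtheorem{example}[defn]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem*{thma}{Theorem}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
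\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\adj}{adj}

\title[The number of local equations of an algebraic set]{A sharp bound for the number of local equations of an algebraic set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex affine algebraic set that is defined by polynomials of degree at most $e$ and whose components have codimension at most $c$. We prove that near each of its points $X$ is the zero locus of $(c-1)e+1$ polynomials. The number of variables, the number of given equations and the singularities of $X$ are arbitrary, and the bound is attained for all $c$ and $e$. In particular, in $n \geq ce$ variables, Faltings' bound for local cohomological dimension is also a bound for the number of local equations. The equations are constructed with the minimal model program. We also bound the number of local equations of non-klt loci and of unions of log canonical centers.
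\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed subset of the complex affine space $\A^n$ and let $x \in X$. The arithmetic rank
\[\ara_x(X)\]
is the least number of polynomials whose zero locus agrees with $X$ in a Zariski neighborhood of $x$. It is at most $n$. Lower bounds for it come from the non-vanishing of local or singular cohomology. Upper bounds require one to produce equations, and good ones are known mainly for special families, such as determinantal varieties \cite{BS} and unions of coordinate subspaces \cite{LyuMonomial}. The survey \cite{LyuSurvey} describes the classical results and problems.

Suppose that all components of $X$ have codimension at most $c$. Faltings proved in \cite{Faltings} that local cohomology with supports in $X$ vanishes in degrees greater than
\begin{equation}\label{faltings}
n - \left\lfloor \frac{n-1}{c} \right\rfloor .
\end{equation}
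This raises the question whether $\ara_x(X)$ is bounded by the same number. Lyubeznik showed in \cite{LyuMonomial} that it is for unions of coordinate subspaces. To our knowledge the general case is open.

One can also ask for a bound that does not involve $n$. If $X$ has pure codimension $c$ and degree $d$, then a classical projection argument defines $X$ by $(c-1)d+1$ equations. When $X$ is given by polynomials of degree $e$, however, $d$ can be as large as $e^c$, and we know of no bound in the literature that is polynomial in $c$ and $e$. Our main result determines the best possible one.

\begin{thma}[Theorem \ref{main} and Example \ref{sharp}]
Let $X \subsetneq \A^n$ be the zero locus of a set of polynomials of degree at most $e$. Suppose that every component of $X$ has codimension at most $c$. Then
\[\ara_x(X) \leq (c-1)e+1\]
for all $x \in X$. For all $c, e \geq 1$ and all $n \geq ce$ there are $X$ and $x$ for which equality holds.
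\end{thma}

When $n \geq ce$ this number does not exceed (\ref{faltings}), so the question above has a positive answer in that range. The theorem also yields a Lefschetz theorem with integer coefficients for arbitrarily singular projective sets, see Corollary \ref{lefschetz}.

The same method gives Faltings' number, with no assumption on degrees, for a class of unions of log canonical centers (Theorem \ref{lcfaltings}). Lyubeznik's theorem over $\C$ is the case of a normal crossings divisor. We show as well that the non-klt locus of a $\Q$-divisor of degree $t$ on projective space is locally defined by $\lfloor t \rfloor$ equations (Proposition \ref{nonklt}).

The main point of the proof is to replace the ideal $\fa$ of the given equations by a better ideal $\fb$ with the same zero locus. If $\lambda > c-1$, then $X$ is exactly the locus where the pair $(\A^n, \fa^\lambda)$ is not canonical. We take for $\fb$ a graded piece of the canonical algebra of this pair, which is finitely generated by \cite{BCHM}. In the homogeneous case, the corresponding minimal model stays log canonical after we add general hyperplanes through the origin with total coefficient $n - \lambda e$. This forces its fiber over the origin to have dimension at most $\lambda e$, and so $\fb$ has a reduction with at most $\lambda e + 1$ generators.

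Several of these ideas are borrowed. Obtaining equations from a finitely generated algebra of ideals goes back to Cowsik \cite{Cowsik}, who used symbolic powers, as did Lyubeznik \cite{LyuMonomial}. Turning equations of low degree into a very singular divisor of low degree is the method of Bertram, Ein and Lazarsfeld \cite{BEL}. Our models are variants of the log canonical modifications of Odaka and Xu \cite{OX}.

We point out two limits of our results. They are proved in characteristic zero only. They are also local: when $X$ is a cone, the equations that we find at the vertex need not be homogeneous, and we do not prove that the projective set is an intersection of $(c-1)e+1$ hypersurfaces.

\section{Conventions}

The following notation is used throughout.

\begin{enumerate}
\item We work over $\C$. Points are closed points. We write $\V(\fb)$ for the zero set of an ideal $\fb$ and $\cI_X$ for the radical ideal of a closed set $X$. If $X \subseteq \PP^N$ is closed, then $\widehat{X} \subseteq \A^{N+1}$ is the affine cone over it.

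\item Our terminology for singularities of pairs is that of \cite{KM}. A divisor over $A$ is a prime divisor on a normal birational model of $A$, which may be $A$ itself. The canonical divisors of all models of $A$ are defined by one rational form.

\item Let $A$ be smooth, let $\fa$ be a non-zero ideal sheaf and let $\lambda \in \Q_{>0}$. The log discrepancy of a divisor $E$ over $A$ is
\[a_E(\fa^\lambda) = 1 + k_E - \lambda \ord_E(\fa),\]
where $k_E$ is the coefficient of $E$ in the relative canonical divisor. The center of a divisor with $a_E(\fa^\lambda) \leq 0$ is called a non-klt center. We write $a_E(Y, \Theta)$ for the log discrepancy with respect to a $\Q$-divisor $\Theta$, which need not be effective.

\item A log resolution of a collection of ideals on $A$ is a projective birational morphism $\pi : W \to A$, with $W$ smooth, on which each ideal becomes invertible. We require that the exceptional locus and the zero sets of these ideals together form a simple normal crossings divisor $\sum E_i$.

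\item Let $\fb$ be a non-zero ideal on a smooth variety $A$ and let $x \in A$. The analytic spread $\ell_x(\fb)$ is one more than the dimension of the fiber over $x$ of the blow-up of $\fb$. It is upper semicontinuous in $x$ and is at most $\dim A$. By \cite{NR}, the ideal $\fb \cdot \cO_{A,x}$ has a reduction generated by $\ell_x(\fb)$ elements. An ideal and its reductions have the same radical, so
\begin{equation}\label{araspread}
\ara_x(\V(\fb)) \leq \ell_x(\fb) \quad \text{for } x \in \V(\fb).
\end{equation}
\end{enumerate}

\section{The locus of small log discrepancies}

We begin by defining the closed sets to which our construction applies.

\begin{defn}
Let $\fa$ be a non-zero ideal sheaf on a smooth variety $A$. Let $\lambda > 0$ and $0 < \theta \leq 1$ be rational numbers. We denote by $Z_\theta(\fa^\lambda)$ the union of the centers of all divisors $E$ over $A$ with $a_E(\fa^\lambda) < \theta$.
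\end{defn}

Since $\theta \leq 1$, this set is contained in $\V(\fa)$. It can be read off from any log resolution.

\begin{lemma}\label{locus}
Let $\pi : W \to A$ be a log resolution of $\fa$, let $a_i = a_{E_i}(\fa^\lambda)$ and put
\begin{equation}\label{defF}
F = \sum_i \max\{\theta - a_i, 0\} \, E_i .
\end{equation}
Then
\[Z_\theta(\fa^\lambda) = \pi(\Supp F) = \V\big(\pi_* \cO_W(-mF)\big)\]
for every integer $m > 0$ such that $mF$ is integral. For all sufficiently small $\theta$ this set is the non-klt locus of $(A, \fa^\lambda)$.
\end{lemma}
\begin{proof}
Clearly $\pi(\Supp F) \subseteq Z_\theta(\fa^\lambda)$. For every $E$ we have
\[a_E(\fa^\lambda) = a_E\Big(W, \sum_i (1-a_i)E_i\Big).\]
Over the complement of $\pi(\Supp F)$, the divisor on the right has simple normal crossings support and coefficients at most $1-\theta$. By \cite[Corollary 2.31]{KM} all its log discrepancies there are at least $\theta$. This proves the first equality. The ideal $\pi_*\cO_W(-mF)$ is contained in the radical ideal of $\pi(\Supp F)$ and contains a power of it, which proves the second. For the last statement, take $\theta$ smaller than all the positive $a_i$.
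\end{proof}

We need two results from the minimal model program. The first is the existence of log terminal models \cite[Theorem 1.2]{BCHM}, combined with the relative base point free theorem \cite[Theorem 3.24]{KM}. The bigness hypotheses of these theorems are automatic for birational morphisms.

\begin{thm}\label{mmp}
Let $\pi : W \to A$ be a projective birational morphism of smooth quasi-projective varieties. Let $\Gamma$ be a $\Q$-divisor on $W$ with simple normal crossings support and coefficients in $[0,1)$. Then there are a normal $\Q$-factorial variety $Y$ and a projective birational morphism $\rho : Y \to A$ with the following properties, where $\phi : W \dashrightarrow Y$ is the induced map and $\Gamma_Y = \phi_*\Gamma$.
\begin{enumerate}
\item[(a)] The inverse of $\phi$ contracts no divisor.
\item[(b)] For all sufficiently divisible $m$, the line bundle $\cO_Y(m(K_Y + \Gamma_Y))$ is $\rho$-generated and
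\[\rho_*\cO_Y(m(K_Y + \Gamma_Y)) = \pi_*\cO_W(m(K_W + \Gamma))\]
as sheaves of rational functions.
\end{enumerate}
\end{thm}

The second limits the number of boundary divisors of a log canonical pair that can contain a given subvariety.

\begin{lemma}\label{count}
Let $(Y, \Theta)$ be a log canonical pair with $Y$ quasi-projective and $\Q$-factorial. Let $T \subseteq Y$ be a closed subvariety. Let $G_j$ be prime divisors containing $T$, not necessarily distinct, and let $b_j \geq 0$ be rational numbers with $\Theta \geq \sum b_j G_j$. Then
\[\sum b_j \leq \codim_Y(T).\]
\end{lemma}
\begin{proof}
Since $Y$ is $\Q$-factorial, the pair $(Y, \sum b_j G_j)$ is log canonical. Cut $Y$ by $\dim T$ general hyperplanes. By \cite[Lemma 5.17]{KM} we obtain a log canonical pair $(Y', \sum b_j G'_j)$ of dimension $\codim_Y(T)$. The divisors $K_{Y'}$ and $G'_j$ are $\Q$-Cartier, and all the $G'_j$ pass through a point of $T \cap Y'$. Under these hypotheses \cite[Theorem 18.22]{FA} states that $\sum b_j \leq \dim Y'$.
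\end{proof}

\section{Minimal models and analytic spread}

This section contains the estimate from which all our results follow.

\begin{setup}\label{setup}\
\begin{enumerate}
\item[(a)] Let $A$ be a smooth affine variety of dimension $n$, let $x \in A$ be a point with ideal $\fm$ and let $\fa$ be a non-zero ideal. Fix rational numbers $\lambda > 0$, $\kappa > 0$ and $0 < \theta \leq 1$. We assume that $x \in Z_\theta(\fa^\lambda)$.

\item[(b)] Let $\pi : W \to A$ be a log resolution of $\fa$ and $\fm$. Put $a_i = a_{E_i}(\fa^\lambda)$ and $s_i = \ord_{E_i}(\fm)$, and define $F$ by (\ref{defF}). We assume that
\begin{equation}\label{hyp}
a_i \geq \kappa s_i \quad \text{whenever } \pi(E_i) = \{x\}.
\end{equation}
\end{enumerate}
\end{setup}

Condition (\ref{hyp}) concerns only the divisors over $x$ that appear on the one resolution $\pi$. The other $a_i$ may be arbitrarily negative. This is what allows us to treat arbitrary singularities later.

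\begin{thm}\label{spread}
In the situation of Setup \ref{setup}, let $m$ be sufficiently divisible and let $\fb = \pi_*\cO_W(-mF)$. Then $\V(\fb) = Z_\theta(\fa^\lambda)$ and
\[\ell_x(\fb) \leq n - \kappa + \theta.\]
\end{thm}
\begin{proof}
The first assertion is part of Lemma \ref{locus}. We prove the second in four steps.

\emph{Step 1: the boundary.} Fix an integer $q > \max\{\lambda, \kappa\}$ and finite sets of generators of $\fa$ and $\fm$. Let $D_1, \ldots, D_q$ be the divisors of general linear combinations of the generators of $\fa$, and define $H_1, \ldots, H_q$ in the same way from $\fm$. Put
\[\Delta = \frac{\lambda}{q} \sum_j D_j, \qquad H = \frac{\kappa}{q} \sum_j H_j.\]
We can write
\[\pi^*D_j = D'_j + \sum_i \ord_{E_i}(\fa) E_i, \qquad \pi^*H_j = H'_j + \sum_i s_i E_i,\]
where $D'_j$ and $H'_j$ are general members of base point free linear systems and may be zero. By Bertini's theorem $\sum E_i + \sum D'_j + \sum H'_j$ is a reduced simple normal crossings divisor. We have
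\[\pi^*(K_A + \Delta) = K_W + \sum_i (1 - a_i) E_i + \frac{\lambda}{q} \sum_j D'_j.\]

Let $P = \sum \max\{a_i - 1, 0\} E_i$. This divisor is effective and has no component in common with $F$. It is $\pi$-exceptional, because $a_i > 1$ implies $k_{E_i} > 0$. Define $\Gamma$ by
\begin{equation}\label{onW}
K_W + \Gamma = \pi^*(K_A + \Delta) + P - F.
\end{equation}
The coefficient of $E_i$ in $\Gamma$ is $1 - \theta$ if $a_i \leq \theta$, is $1 - a_i$ if $\theta \leq a_i \leq 1$, and is $0$ if $a_i \geq 1$. The remaining components of $\Gamma$ have coefficient $\lambda/q$. Thus Theorem \ref{mmp} applies to $\Gamma$.

\emph{Step 2: the minimal model principalizes $\fb$.} Let $\rho : Y \to A$ and $\phi$ be given by Theorem \ref{mmp}, and denote push-forward along $\phi$ by a subscript $Y$. By part (a) of that theorem, (\ref{onW}) gives
\[K_Y + \Gamma_Y = \rho^*(K_A + \Delta) + P_Y - F_Y.\]
By part (b), the divisor $P_Y - F_Y$ is $\rho$-nef. Moreover $\rho_*(F_Y - P_Y) = \pi_*F$ is effective. The negativity lemma \cite[Lemma 3.39]{KM} shows that $F_Y - P_Y$ is effective. As $F_Y$ and $P_Y$ have no common component, $P_Y = 0$. Therefore
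\begin{equation}\label{onY}
K_Y + \Gamma_Y = \rho^*(K_A + \Delta) - F_Y.
\end{equation}

Now take $m$ sufficiently divisible. From (\ref{onW}), (\ref{onY}) and Theorem \ref{mmp}(b) we see that $\cO_Y(-mF_Y)$ is $\rho$-generated and that
\[\rho_*\cO_Y(-mF_Y) = \pi_*\cO_W(m(P - F)).\]
The sheaf on the right is $\fb$. Indeed, its sections are regular functions on $A$ because $P$ is exceptional, and on regular functions the components of $P$ impose no condition. It follows that
\begin{equation}\label{principal}
\fb \cdot \cO_Y = \cO_Y(-mF_Y).
\end{equation}
Hence $Y$ maps onto the blow-up of $\fb$, and
\begin{equation}\label{fiber}
\ell_x(\fb) \leq \dim \rho^{-1}(x) + 1.
\end{equation}
Since $x \in \V(\fb)$, equation (\ref{principal}) also shows that $\rho^{-1}(x) \subseteq \Supp F_Y$.

\emph{Step 3: the pair $(Y, \Gamma_Y + \rho^*H)$ is log canonical.} Let $E$ be any divisor over $A$. By (\ref{principal}) and the inclusion $\fb \cdot \cO_W \subseteq \cO_W(-mF)$,
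\[\ord_E(F_Y) = \frac{1}{m} \ord_E(\fb) \geq \ord_E(F).\]
Using first (\ref{onY}) and then (\ref{onW}), we get
\begin{align*}
a_E(Y, \Gamma_Y + \rho^*H) &= a_E(A, \Delta + H) + \ord_E(F_Y) \\
&\geq a_E(A, \Delta + H) + \ord_E(F) \\
&= a_E(W, \Gamma - P + \pi^*H).
\end{align*}
The divisor $\Gamma - P + \pi^*H$ has simple normal crossings support. Its coefficient along $E_i$ is
\[1 - \max\{a_i, \theta\} + \kappa s_i.\]
This is at most $1$: the claim is clear if $s_i = 0$, and otherwise it follows from (\ref{hyp}). The other coefficients are $\lambda/q$ and $\kappa/q$, both less than $1$. By \cite[Corollary 2.31]{KM} the last log discrepancy above is non-negative, as required.

\emph{Step 4: the dimension of the fiber.} Let $T$ be an irreducible component of $\rho^{-1}(x)$. By Step 2, some component $G_0$ of $F_Y$ contains $T$. By Step 1, its coefficient in $\Gamma_Y$ is $1 - \theta$. Each $H_j$ passes through $x$, so the effective Cartier divisor $\rho^*H_j$ has a component $G_j$ containing $T$. Then
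\[\Gamma_Y + \rho^*H \geq (1 - \theta) G_0 + \frac{\kappa}{q} \sum_{j=1}^q G_j.\]
Step 3 and Lemma \ref{count} give $1 - \theta + \kappa \leq n - \dim T$. Together with (\ref{fiber}) this proves the theorem.
\end{proof}

\section{Equations of bounded degree}

A homogeneous ideal has a log resolution with a single divisor over the origin, and the log discrepancy of that divisor depends only on the degree. This turns Theorem \ref{spread} into the following statement.

\begin{thm}\label{cone}
Let $\fa$ be a non-zero ideal sheaf on $\PP^N$ generated by forms of degree $e$. Let $\lambda > 0$ and $0 < \theta \leq 1$ be rational, and suppose that $Z = Z_\theta(\fa^\lambda)$ is not empty. Then there is a homogeneous ideal $\fb \subseteq \C[x_0, \ldots, x_N]$ with $\V(\fb) = \widehat{Z}$ and
\[\ell_y(\fb) \leq \lambda e + \theta \quad \text{for all } y \in \widehat{Z}.\]
\end{thm}
\begin{proof}
If $\lambda e \geq N+1$ then the radical ideal of $\widehat{Z}$ will do. So assume that $\kappa := N + 1 - \lambda e$ is positive. Let $A = \A^{N+1}$, let $\fm$ be the ideal of the origin and let $\widehat{\fa}$ be the ideal on $A$ generated by the given forms.

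Choose a log resolution $\mu : P' \to \PP^N$ of $\fa$, with divisor $E'_1 + \cdots + E'_s$. Let $W$ be the total space of $\mu^*\cO(-1)$. It is the fiber product over $\PP^N$ of $P'$ and the blow-up of the origin of $A$, so there is a projective birational morphism $\pi : W \to A$. Let $E_0 \subseteq W$ be the zero section and let $E_i$, for $i \geq 1$, be the preimage of $E'_i$. Then
\begin{align*}
\fm \cdot \cO_W &= \cO_W(-E_0), \\
\widehat{\fa} \cdot \cO_W &= \cO_W\Big(-eE_0 - \sum_{i \geq 1} \ord_{E'_i}(\fa) E_i\Big), \\
K_{W/A} &= N E_0 + \sum_{i \geq 1} k_{E'_i} E_i.
\end{align*}
Thus $\pi$ is a log resolution of $\widehat{\fa}$ and $\fm$. For $i \geq 1$ the divisors $E_i$ and $E'_i$ have the same log discrepancy, and $\pi(E_i)$ is the cone over $\mu(E'_i)$. Since $Z$ is not empty, Lemma \ref{locus} gives $Z_\theta(\widehat{\fa}^\lambda) = \widehat{Z}$.

The only divisor on $W$ that maps to the origin is $E_0$. It has $s_0 = 1$ and $a_0 = \kappa$, so (\ref{hyp}) holds. Theorem \ref{spread} gives an ideal $\fb$ with zero set $\widehat{Z}$ and
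\[\ell_0(\fb) \leq N + 1 - \kappa + \theta = \lambda e + \theta.\]
The scaling action of $\C^*$ on $A$ lifts to $W$ and preserves every $E_i$, so $\fb$ is homogeneous. The function $y \mapsto \ell_y(\fb)$ is therefore invariant under scaling. Being upper semicontinuous, it takes its maximum at the origin.
\end{proof}

Our main theorem is the case $\theta = 1$.

\begin{thm}\label{main}
Let $X \subsetneq \A^n$ be the zero locus of a set of polynomials of degree at most $e$, and suppose that every component of $X$ has codimension at most $c$. Then there is an ideal $\fb$ with $\V(\fb) = X$ such that
\[\ara_x(X) \leq \ell_x(\fb) \leq (c-1)e + 1 \quad \text{for all } x \in X.\]
\end{thm}
\begin{proof}
We may assume that $X$ is not empty. Identify $\A^n$ with the chart $x_0 \neq 0$ of $\PP^n$. Homogenize the given polynomials to forms of degree exactly $e$, and let $\fa$ be the ideal sheaf that they generate. Fix a rational number $0 < \epsilon < 1/e$ and put
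\[\lambda = c - 1 + \epsilon, \qquad Z = Z_1(\fa^\lambda).\]

We claim that $Z \cap \A^n = X$. One inclusion holds because $Z \subseteq \V(\fa)$. For the other, let $X'$ be a component of $X$, and let $E$ be the divisor obtained by blowing up its generic point. Then $1 + k_E = \codim X' \leq c$ and $\ord_E(\fa) \geq 1$. Hence $a_E(\fa^\lambda) \leq c - \lambda < 1$, and $X' \subseteq Z$.

By Theorem \ref{cone}, the cone $\widehat{Z}$ is the zero set of an ideal whose analytic spread at every point is at most
\[\lfloor \lambda e + 1 \rfloor = (c-1)e + 1.\]
Let $\fb$ be the restriction of this ideal to the hyperplane $x_0 = 1$. Then $\V(\fb) = X$. The blow-up of $\fb$ is a closed subscheme of the blow-up of the original ideal, so restriction does not increase the analytic spread. The remaining inequality is (\ref{araspread}).
\end{proof}

The number (\ref{faltings}) is a non-decreasing function of $n$ and equals $(c-1)e+1$ at $n = ce$. So Theorem \ref{main} shows that it bounds $\ara_x(X)$ whenever $n \geq ce$. The next example, which is standard, shows that the theorem is optimal throughout this range.

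\begin{example}\label{sharp}
Let $n \geq ce$. Choose $e$ disjoint sets of $c$ coordinates on $\A^n$, let $L_j$ be the linear space defined by the $j$-th set and let $X = L_1 \cup \cdots \cup L_e$. Then $X$ has pure codimension $c$ and is defined by monomials of degree $e$. We claim that $\ara_0(X) \geq (c-1)e+1$. This is clear if $c = 1$. If $c \geq 2$, then
\[\A^n \setminus X = (\A^c \setminus \{0\})^e \times \A^{n-ce},\]
and the K\"unneth formula gives
\[H^{(c-1)e+1}_X(\A^n, \cO) = H^{(c-1)e}(\A^n \setminus X, \cO) \neq 0.\]
This module is graded, so its localization at the origin is non-zero. Computing that localization by the \v{C}ech complex of a set of local equations proves the claim.

There are irreducible examples too. The maximal minors of a generic $e \times (e+c-1)$ matrix define a variety of codimension $c$, whose arithmetic rank is $(c-1)e+1$ by \cite{BS}.
\end{example}

\begin{remark}
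In Theorem \ref{main} one cannot always take $\fb = \cI_X$. Attach $k$ leaves to each vertex of the complete graph on $k \geq 3$ vertices, and let $I$ be the ideal generated by the products $x_u x_v$ over all edges $uv$. This ideal is radical and its minimal primes have heights $k$ and $2k-1$, so our bound is $4k-3$. The graph is connected and not bipartite, so its incidence matrix has rank equal to the number of vertices. Hence $\ell_0(I) = k^2+k$.
\end{remark}

Local equations at the vertex of a cone are enough to give global cohomological consequences, by the usual arguments.

\begin{cor}\label{lefschetz}
Let $X \subsetneq \PP^N$ be a non-empty closed set defined by forms of degree at most $e$, all of whose components have codimension at most $c$. Let $U = \PP^N \setminus X$.
\begin{enumerate}
\item[(a)] $H^i(U, \cF) = 0$ for every coherent sheaf $\cF$ on $U$ and every $i > (c-1)e$.
\item[(b)] $H^i(\PP^N, X; \Z) = 0$ for every $i < N - (c-1)e$.
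\end{enumerate}
\end{cor}
\begin{proof}
Put $r = (c-1)e+1$. By Theorem \ref{main}, the cone $\widehat{X}$ is defined near each of its points by $r$ equations. So $H^{i+1}_{\widehat{X}}(M) = 0$ for $i \geq r$ and every module $M$. If $M$ is a graded module whose sheaf extends $\cF$, then $H^i(U, \cF)$ is the part of degree zero of this group. This proves (a).

For (b), choose a ball $B$ around the origin of $\C^{N+1}$ in which $\widehat{X}$ is defined by $g_1, \ldots, g_r$. The $r$ open sets $B \cap \{g_j \neq 0\}$ cover $B \setminus \widehat{X}$. They and their intersections are Stein, so they have no homology above degree $N+1$ by \cite{AF}. The Mayer--Vietoris sequence gives $H_j(B \setminus \widehat{X}) = 0$ for $j > N + r$. The projection $B \setminus \widehat{X} \to U$ is a bundle of punctured discs, with Gysin sequence
\[H_{j+2}(U) \to H_j(U) \to H_{j+1}(B \setminus \widehat{X}).\]
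By descending induction, $H_j(U) = 0$ for $j \geq N + r$. Finally, $H^i(\PP^N, X) \cong H_{2N-i}(U)$ by Poincar\'e duality.
\end{proof}

\section{Non-klt loci and log canonical centers}

We now apply Theorem \ref{cone} with $\theta$ close to zero. The next statement covers the non-klt locus of an arbitrary pair, as well as any union of log canonical centers of a log canonical pair. A $\Q$-divisor of degree $t$ is the case where $\fa$ is principal and $\lambda e = t$.

\begin{prop}\label{nonklt}
Let $\fa$ be a non-zero ideal sheaf on $\PP^N$ generated by forms of degree $e$, and let $\lambda \in \Q_{>0}$. Let $X$ be a non-empty finite union of non-klt centers of $(\PP^N, \fa^\lambda)$, and suppose that this pair is log canonical outside $X$. Then
\[\ara_y(\widehat{X}) \leq \lfloor \lambda e \rfloor \quad \text{for all } y \in \widehat{X}.\]
\end{prop}
\begin{proof}
Let $\fc$ be an ideal sheaf with zero set $X$, generated by forms of some degree $e'$. Choose a rational $\epsilon > 0$ with $\lambda e + \epsilon e' < \lfloor \lambda e \rfloor + 1$. For a rational number $0 < \delta < 1$, write
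\[(1-\delta)\lambda = u\lambda', \qquad \epsilon = v\lambda'\]
with $u$ and $v$ positive integers, and put $\fa' = \fa^u \fc^v$. This ideal is generated by forms of degree $ue + ve'$, and
\[t' := \lambda'(ue + ve') < \lfloor \lambda e \rfloor + 1.\]
For every divisor $E$ over $\PP^N$,
\[a_E\big((\fa')^{\lambda'}\big) = (1-\delta)\, a_E(\fa^\lambda) + \delta(1 + k_E) - \epsilon \ord_E(\fc).\]

If the center of $E$ is not contained in $X$, this number is positive. On the other hand, each component of $X$ is the center of a divisor $E$ with $a_E(\fa^\lambda) \leq 0$ and $\ord_E(\fc) \geq 1$. For these finitely many divisors the number is negative once $\delta$ is small enough. Fix such a $\delta$. Then $X$ is the non-klt locus of $(\fa')^{\lambda'}$. By Lemma \ref{locus} we can choose $\theta$ with $X = Z_\theta((\fa')^{\lambda'})$ and $t' + \theta < \lfloor \lambda e \rfloor + 1$. The result follows from Theorem \ref{cone} and (\ref{araspread}).
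\end{proof}

Through adjunction, this bounds the number of equations of a locus that is intrinsic to a singular variety.

\begin{cor}
Let $V \subseteq \PP^N$ be a normal local complete intersection variety of codimension $c$ whose ideal sheaf is generated by forms of degree $e$. Suppose that the locus $\Sigma$ of non-rational singularities of $V$ is not empty. Then $\ara_y(\widehat{\Sigma}) \leq ce$ for all $y \in \widehat{\Sigma}$.
\end{cor}
\begin{proof}
Let $\pi : W \to \PP^N$ be a log resolution of $\cI_V$ that agrees with the blow-up of $V$ over the generic point of $V$. Let $E_0$ be the divisor dominating $V$ and put $a_i = a_{E_i}(\cI_V^c)$, so that $a_0 = 0$. Takagi's adjoint ideal is
\[\adj_V(\PP^N) = \pi_*\cO_W\Big(\sum_{i \neq 0} (a_i - 1)E_i\Big).\]
The $a_i$ are integers, so its zero set is the union of the $\pi(E_i)$ with $i \neq 0$ and $a_i \leq 0$. This is a finite union of non-klt centers contained in $V$, and $(\PP^N, \cI_V^c)$ is log canonical outside it.

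For a normal local complete intersection, the restriction theorem of \cite{Takagi} and \cite[Theorem 5.1]{Eisenstein} states that $\adj_V(\PP^N) \cdot \cO_V$ is the multiplier ideal of $V$. So the zero set above is the non-klt locus of $V$. As $V$ is Gorenstein, that locus is $\Sigma$ by \cite[Corollary 5.24]{KM}. Now apply Proposition \ref{nonklt} with $\lambda = c$.
\end{proof}

For $e \geq 3$ this bound is attained by a cone over a smooth complete intersection of $c$ hypersurfaces of degree $e$ in $\PP^{ce-1}$. In that case $\Sigma$ is the vertex, which has codimension $ce$.

Our last result makes no assumption on degrees. Here (\ref{hyp}) comes from log canonicity instead of homogeneity.

\begin{thm}\label{lcfaltings}
Let $A$ be a smooth variety of dimension $n$ and let $D$ be an effective $\Q$-divisor with $(A, D)$ log canonical. Let $X \subsetneq A$ be a closed set whose components $X_j$ satisfy
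\[\mult_{X_j}(D) = \codim_A(X_j) \leq c.\]
Then for all $x \in X$,
\[\ara_x(X) \leq n - \left\lfloor \frac{n-1}{c} \right\rfloor.\]
\end{thm}
\begin{proof}
After shrinking $A$ around $x$, we may assume that $A$ is affine and that $D = \lambda_0 \operatorname{div}(g)$ for a regular function $g$. Put $\fa = (g) + \cI_X^l$, where $l$ is at least the order of $g$ along every $X_j$. Then $\V(\fa) = X$, the pair $(A, \fa^{\lambda_0})$ is log canonical, and $\fa$ has the same order as $g$ along each $X_j$.

Let $0 < \delta < 1/c$ be rational and put $\lambda = (1-\delta)\lambda_0$. For every divisor $E$ over $A$,
\[a_E(\fa^\lambda) = \delta(1 + k_E) + (1-\delta)\, a_E(\fa^{\lambda_0}).\]
If $E$ is obtained by blowing up the generic point of $X_j$, this equals $\delta \codim_A(X_j) < 1$. Therefore $Z_1(\fa^\lambda) = X$. The ideal $\fm$ of $x$ has log canonical threshold $n$, so every $E$ satisfies
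\[a_E(\fa^\lambda) \geq \delta(1 + k_E) \geq \delta n \ord_E(\fm).\]
Thus (\ref{hyp}) holds on any log resolution with $\kappa = \delta n$. Theorem \ref{spread} with $\theta = 1$ gives $\ara_x(X) \leq n + 1 - \delta n$. Letting $\delta$ tend to $1/c$, we obtain
\[\ara_x(X) \leq n + 1 - \left\lceil \frac{n}{c} \right\rceil = n - \left\lfloor \frac{n-1}{c} \right\rfloor. \qedhere\]
\end{proof}

\begin{remark}
If $D$ is the union of the coordinate hyperplanes of $\A^n$, then Theorem \ref{lcfaltings} applies to every union of coordinate subspaces, and we recover the bound of \cite{LyuMonomial} over $\C$. It also applies to every $X$ of pure codimension $c$ such that $\cI_X$ has log canonical threshold $c$. For this, work locally and take $D = \frac{c}{q}(D_1 + \cdots + D_q)$, where $q > c$ and the $D_j$ are defined by general linear combinations of generators of $\cI_X$.
\end{remark}

\begin{thebibliography}{99}

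\bibitem{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. (2) \textbf{69} (1959), 713--717.

\bibitem{BEL} A.~Bertram, L.~Ein and R.~Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{BS} W.~Bruns and R.~Schw\"anzl, \emph{The number of equations defining a determinantal variety}, Bull. London Math. Soc. \textbf{22} (1990), 439--445.

\bibitem{Cowsik} R.~C.~Cowsik, \emph{Symbolic powers and number of defining equations}, in Algebra and its applications (New Delhi, 1981), Lecture Notes in Pure and Appl. Math. 91, Dekker, 1984, 13--14.

\bibitem{Eisenstein} E.~Eisenstein, \emph{Generalizations of the restriction theorem for multiplier ideals}, arXiv preprint, 2010.

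\bibitem{Faltings} G.~Faltings, \emph{\"Uber lokale Kohomologiegruppen hoher Ordnung}, J. Reine Angew. Math. \textbf{313} (1980), 43--51.

\bibitem{FA} J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\bibitem{LyuMonomial} G.~Lyubeznik, \emph{On the arithmetical rank of monomial ideals}, J. Algebra \textbf{112} (1988), 86--89.

\bibitem{LyuSurvey} G.~Lyubeznik, \emph{A survey of problems and results on the number of defining equations}, in Commutative algebra (Berkeley, 1987), Math. Sci. Res. Inst. Publ. 15, Springer, 1989, 375--390.

\bibitem{NR} D.~G.~Northcott and D.~Rees, \emph{Reductions of ideals in local rings}, Proc. Cambridge Philos. Soc. \textbf{50} (1954), 145--158.

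\bibitem{OX} Y.~Odaka and C.~Xu, \emph{Log-canonical models of singular pairs and its applications}, Math. Res. Lett. \textbf{19} (2012), 325--334.

\bibitem{Takagi} S.~Takagi, \emph{Adjoint ideals along closed subvarieties of higher codimension}, J. Reine Angew. Math. \textbf{641} (2010), 145--162.

\end{thebibliography}

\end{document}
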